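\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{notation}{Notation}

\def\RR{\mathbb{R}}
\def\a{\mathfrak{a}}
\def\d{\mathrm{d}}
\def\id{\mathrm{id}}
\def\Sd{\mathrm{Sd}}

\begin{document}

\title{Continuous characteristic classes of foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a real characteristic class of foliations is continuous in the sense of Bott and Haefliger if and only if it is a polynomial in the Pontryagin classes of the normal bundle. Hence their conjecture, which identifies the continuous cohomology of Haefliger's classifying space with Gelfand-Fuks cohomology, fails in every codimension.

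We also prove that, if continuity is only required along smooth families of smooth simplices, then the continuous classes are exactly those of Gelfand and Fuks. This has an application to differential forms on the nerve of Haefliger's groupoid.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $\Gamma$ be the groupoid of germs of smooth local diffeomorphisms of $\RR^n$, $n\geq1$, with its sheaf topology. The real cohomology of its classifying space $B\Gamma$ is the ring of characteristic classes of foliations of codimension $n$. We find out which of these classes depend continuously on the jets of the transition functions. In rough terms, the answer is the Pontryagin classes when all simplices are allowed, and the Gelfand-Fuks classes when only smooth simplices are.

Here is the exact question. Let $J$ be the groupoid of $\infty$-jets of local diffeomorphisms, with the inverse limit topology, and let $\pi\colon B\Gamma\to BJ$ be the natural map. A real singular cochain $c$ on $B\Gamma$ is \textbf{continuous} if $c(\sigma)$ is a continuous function of $\pi\circ\sigma$ for the compact-open topology. Write $H^*_c(B\Gamma\to BJ)$ for the cohomology of these cochains. On the other side, the Lie algebra $\a_n$ of formal vector fields has a characteristic homomorphism (\cite{BH})
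$$\chi\colon H^*(\a_n,O_n)\longrightarrow H^*(B\Gamma)\ ,$$
whose source is finite dimensional and whose image contains the Pontryagin and Godbillon-Vey classes. Bott and Haefliger conjectured that, in analogy with the van Est theorem,
\begin{equation}\label{Conj}
H^*_c(B\Gamma\to BJ)\,=\,H^*(\a_n,O_n)\ .
\end{equation}
We follow the formulation recorded by Mostow (\cite{Mostow78}), who denotes the left hand side by $T_c$; see also \cite{Bott75}, \cite{Mostow76} and \cite{Stasheff}.

Our first result (Theorem \ref{MainOne}) is that the image of $H^*_c(B\Gamma\to BJ)$ in $H^*(B\Gamma)$ is the ring generated by the Pontryagin classes. Thus no isomorphism (\ref{Conj}) is compatible with $\chi$. For $n\geq2$ there is no isomorphism at all, because the left hand side turns out to be infinite dimensional.

The closest earlier work is due to Haefliger and to Mostow. Haefliger (\cite{Haefliger76}) proved the analogue of (\ref{Conj}) for differential forms whose coefficients are \emph{smooth} functions of the jets, and Accornero-Crainic (\cite{AC}) extended his theory to flat Cartan groupoids. Mostow (\cite{Mostow78}) studied an obstruction to passing from smooth to continuous cohomology, which is non-trivial for a singular foliation of the plane. He proposed to approach the conjecture with intermediate theories, whose cochains vary in a $C^k$ manner. That left open whether low regularity could produce new characteristic classes.

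Our second result (Theorem \ref{MainTwo}) deals with this question. If a cocycle on the smooth simplices of $B\Gamma$ is merely continuous along smooth one-parameter families, then its class lies in the image of $\chi$; and every class in that image arises in this way. Both theorems describe subspaces of $H^*(B\Gamma)$. We do not compute the kernels of the maps from the continuous theories to $H^*(B\Gamma)$.

The plan comes from the classification of natural operations on forms by Navarro and Sancho (\cite{NS}). There, regularity at one jet controls an operation on a neighbourhood defined by finitely many derivatives, and homotheties then leave only a finite dimensional problem of invariant theory. For a continuous cochain, the first step only yields a bound. We show that the neighbourhoods in question are simply connected for the sheaf topology when $n\geq2$, so that Gromov's theorem on bounded cohomology makes a bound sufficient; a simplicial variant covers $n=1$. The second step gives Theorem \ref{MainTwo}, once the cocycle has been averaged over random changes of charts. Apart from Gromov's theorem, we only quote standard facts from topology, analysis and the theory of Haefliger structures.

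In the Appendix we deduce that Haefliger's complex of forms gives no new classes when its coefficients are only assumed to be continuous.

\section{Preliminaries}

All cochains have real coefficients. We write $K=O_n$, and $D_r$ for the closed ball of radius $r$ about the origin of $\RR^n$.

\subsection{Germs, jets and classifying spaces}

Let $\Gamma_p$ be the space of families $(\gamma_{ij})_{0\leq i,j\leq p}$ in $\Gamma$ with $\gamma_{ij}\gamma_{jk}=\gamma_{ik}$. These form a simplicial space $\Gamma_\bullet$, and $J_\bullet$ is defined likewise. Through $(\gamma_{10},\dots,\gamma_{p0})$, we regard $\Gamma_p$ and $J_p$ as open sets in the spaces of germs and of $\infty$-jets of maps $\RR^n\to\RR^{np}$.

\begin{definition}
A \textbf{tube} is a subset of $J_p$ that consists of all the jets $j^\infty_xf$ with
$$x\in\Omega\ ,\qquad |\partial^a(f-f_0)(x)|<\varepsilon\quad\text{for }|a|\leq k\ ,$$
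for some open ball $\Omega$, smooth map $f_0\colon\Omega\to\RR^{np}$, integer $k$ and $\varepsilon>0$.
\end{definition}

Tubes are contractible, and they form a basis of the topology of $J_p$. The next lemma is an elementary instance of the flexibility of multivalued holonomic sections (compare \cite{GromovPDR}).

\begin{lemma}\label{Tube}
The inverse image in $\Gamma_p$ of a tube is path connected. If $n\geq2$, it is simply connected.
\end{lemma}

\begin{proof}
Subtracting $f_0$, we may work with the space $\mathcal T$ of germs $f_x$ such that $x\in\Omega$ and $|\partial^af(x)|<\varepsilon$ for $|a|\leq k$. Call \emph{sheet} the set of germs of one map $f$ over an open ball whose closure lies in $\Omega$, when $f$ is smooth and satisfies these inequalities on that closure. Sheets are open and contractible, and they cover $\mathcal T$. Given a sheet $f$ and a smooth function $\psi$, the map
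$$f^\psi:=\bigl(t+(t'-t)\psi\bigr)f$$
is again a sheet for all $t,t'\in[0,1]$ with $|t-t'|$ small enough.

Take $\psi=1$ near $x$ and $\psi=0$ near another point $x'$ of the ball. The sheet $f^\psi$ joins $(t'f)_x$ to $(tf)_{x'}$, and the sheet $tf$ joins the latter to $(tf)_x$. After finitely many steps $f_x$ is joined to the zero section, which is connected.

Now let $n\geq2$. Up to free homotopy, a loop is described by sheets $f_a$ over balls $\Omega_a$, with $a\in\mathbb Z/N$, and by distinct points $x_a\in\Omega_a\cap\Omega_{a+1}$ near which $f_a=f_{a+1}$. It runs from $x_{a-1}$ to $x_a$ inside the $a$-th sheet. Let $\ell_t$ be the loop described by the $tf_a$. As $\ell_0$ is contractible, it is enough to prove that $\ell_t\simeq\ell_{t'}$ when $|t-t'|$ is small.

Choose disjoint open balls $W_a\subset\Omega_a\cap\Omega_{a+1}$ about the $x_a$, on which $f_a=f_{a+1}$. Let $\rho_a$ be equal to $1$ near $x_a$ and have as support a closed ball in $W_a$, and put $\psi_a=\rho_{a-1}+\rho_a$. Consecutive sheets $f_a^{\psi_a}$ agree on $W_a$, so they describe a loop $\ell$.

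We may slide $x_a$ inside $W_a$ until it leaves the support of $\rho_a$, and then travel within the connected sets $\Omega_a\setminus\operatorname{supp}\psi_a$. There $f_a^{\psi_a}=tf_a$, and therefore $\ell\simeq\ell_t$.

Next, take two arcs in $\Omega_a$ from $x_{a-1}$ to $x_a$ that only meet at their ends. Since $\psi_a=1$ near the ends, some smooth function $\tilde\psi_a$ equals $\psi_a$ near the first arc and $1$ near the second. The contractible sheet $f_a^{\tilde\psi_a}$ contains the lift of the first arc to $f_a^{\psi_a}$ and the lift of the second to $t'f_a$. Hence $\ell\simeq\ell_{t'}$.
\end{proof}

We use Milnor's model of the classifying space (\cite{Haefliger71}). A point of $B\Gamma$ is a finitely supported sequence $t_0,t_1,\dots\geq0$ with sum $1$, together with elements $\gamma_{ij}\in\Gamma$, given for $t_it_j\neq0$, such that $\gamma_{ij}\gamma_{jk}=\gamma_{ik}$. The topology is the coarsest one for which the $t_i$, and the $\gamma_{ij}$ on their domains, are continuous. The space $BJ$ is defined in the same way, and $\pi$ is onto by Borel's lemma.

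\begin{lemma}\label{BJ}
The space $BJ$ is separable and metrisable, and it deformation retracts onto $BGl_n$. It has a basis of contractible open sets $O$ such that, if $n\geq2$, the sets $\pi^{-1}O$ are simply connected.
\end{lemma}

\begin{proof}
Take countably many bounded functions $\phi$ that define the topology of $J$. The functions $t_i$ and $t_it_j\phi(\gamma_{ij})$ embed $BJ$ in $\RR^{\mathbb N}$.

An element of $J$ is a triple $(b,a,g)$ formed by its target, its source and a formal series without constant term. The functors
$$(b,a,g)\longmapsto\bigl(\lambda b,\ \lambda a,\ \lambda^{-1}g(\lambda\,\cdot)\bigr)$$
extend continuously to $\lambda=0$, and they give the deformation.

Finally, let $(t^0,\gamma^0)\in BJ$, and let $I$ be the support of $t^0$. A basis of neighbourhoods $O$ is obtained by asking that $|t_i-t_i^0|<\varepsilon$ for $i\in I$, with $\varepsilon$ small, and that $(\gamma_{ij})_{i,j\in I}$ lie in a tube. Moving $t$ linearly to $t^0$ deforms $O$ onto the tube, and $\pi^{-1}O$ onto its inverse image. Lemma \ref{Tube} applies.
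\end{proof}

In particular, $H^*(BJ)=\RR[p_1,\dots,p_{[n/2]}]$, and $\pi^*p_i$ is the $i$-th Pontryagin class of the normal bundle.

Let $S_0\subset\dots\subset S_p$ be a complete flag of faces of $\Delta^p$, with barycentres $\hat S_i$. The formula
$$\beta_p\Bigl(\sum t_i\hat S_i,\ \gamma\Bigr):=\bigl(t_i\,;\ \gamma_{\min S_i,\,\min S_j}\bigr)$$
defines maps $\beta_p\colon\Delta^p\times\Gamma_p\to B\Gamma$, continuous for both the sheaf and the jet topologies. They are compatible with faces, so they give a map $\beta\colon\|\Gamma_\bullet\|\to B\Gamma$ on the fat realisation.

\subsection{Cycles and homotheties}

\begin{definition}
A \textbf{foliated cycle} of dimension $d$ is a closed oriented $d$-manifold $X$, together with a Euclidean vector bundle $\nu\to X$ of rank $n$ and a foliation $\mathcal F$ of codimension $n$, defined near the zero section and transverse to the fibres.
\end{definition}

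The zero section pulls $\mathcal F$ back to a Haefliger structure on $X$. So each $\alpha\in H^d(B\Gamma)$ gives a number $\langle\alpha,X\rangle$. Every Haefliger structure on $X$ is homotopic to one of this kind (\cite{Haefliger71}). By Thom's representability theorem, these numbers determine $\alpha$.

Let $P\to X$ be the bundle of orthonormal frames $e\colon\RR^n\to\nu_x$. For frames $e,e'$ over nearby points, let $g(e,e')$ be the holonomy of $\mathcal F$ from the fibre of $e'$ to that of $e$, read in these frames. It is defined near $0\in\RR^n$, where
$$g(e,e)=\id\ ,\quad g(e,e')g(e',e'')=g(e,e'')\ ,\quad g(ek,e'k')=k^{-1}g(e,e')k'$$
for $k,k'\in K$. The formula
$$\theta(\dot e(0)):=\tfrac{\d}{\d t}\big|_{t=0}\,g(e(0),e(t))$$
defines a $1$-form on $P$ with values in vector fields near $0$. Its Taylor series is, up to sign, the $\a_n$-valued Maurer-Cartan form of \cite{BH}. Thus a $K$-basic cochain $\omega$ of $\a_n$ gives a form $\omega(\theta)$ on $X$, with $\d(\omega(\theta))=\pm(\d\omega)(\theta)$. For a $d$-cocycle,
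\begin{equation}\label{Chi}
\langle\chi[\omega],X\rangle=\int_X\omega(\theta)\ .
\end{equation}

Conjugating by the homothety of ratio $\lambda>0$, we obtain
$$g_\lambda(e,e')(v)=\lambda^{-1}g(e,e')(\lambda v)\ ,\qquad\theta^\lambda(w)(v)=\lambda^{-1}\theta(w)(\lambda v)\ .$$
We always take $\lambda$ so small that these are defined on $D_3$. For fixed $\lambda$, the map $g_\lambda(e,e')$ approaches $K$ in the $C^\infty$ topology as the base points of $e$ and $e'$ approach each other.

\begin{notation}
Fix a small $\varepsilon_0>0$. Let $V$ be the open subset of the Fr\'echet space $C^\infty(D_1,\RR^n)$ formed by the maps at $C^2$ distance less than $\varepsilon_0$ from $K$. It is stable under $K$, and its elements are embeddings $y$ with $D_{3/4}\subset y(D_1)\subset D_{3/2}$.
\end{notation}

Let $R=\sum x_i\partial_i$ be the radial field, let $y=(y_0,\dots,y_d)\in V^{d+1}$ and let $t\in\Delta^d$. The field $\sum t_i\,(y_i)_*R$ is $C^1$-close to $R$ on $D_{1/2}$. So it has there a unique zero $b_y(t)$, which is close to the origin and depends smoothly on $(t,y)$. Define
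$$\gamma_y\colon\Delta^d\to\Gamma_d\ ,\qquad\gamma_y(t)_{ij}:=\text{germ of }y_i^{-1}y_j\text{ at }y_j^{-1}b_y(t)\ .$$
This construction commutes with taking faces. If $g$ is an embedding of $D_2$, and both $y$ and $gy=(gy_0,\dots,gy_d)$ lie in $V^{d+1}$, then the uniqueness of the zero gives
\begin{equation}\label{Invariance}
b_{gy}=g\circ b_y\ ,\qquad\gamma_{gy}=\gamma_y\ .
\end{equation}

\begin{lemma}\label{Small}
Fix a foliated cycle $X$, a ratio $\lambda$ and a compact set $Q\subset V$. Take a sufficiently fine smooth triangulation of $X$ and any total order of its vertices. For each vertex $v$, take any frame $e_v$ over $v$ and any $u_v\in Q$. Then, for each simplex $\tau=(v_0<\dots<v_d)$, the tuple
$$y_\tau:=\bigl(g_\lambda(e_{v_0},e_{v_i})\circ u_{v_i}\bigr)_{0\leq i\leq d}$$
lies in $V^{d+1}$. The maps $t\mapsto(t,\gamma_{y_\tau}(t))$ glue to a map $X\to\|\Gamma_\bullet\|$, whose composite with $\beta$ is homotopic to the classifying map of $X$.
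\end{lemma}

\begin{proof}
The first assertion follows from compactness, and the gluing from (\ref{Invariance}). Over a neighbourhood of the closed star of $v$, let $\phi_v$ be the projection along $\mathcal F$ onto the fibre $\nu_v$, followed by $(\lambda e_vu_v)^{-1}$. These submersions define $\mathcal F$, and their transition maps over $\tau$ are the $y_i^{-1}y_j$, for $y=y_\tau$.

If $x\in\tau$ has barycentric coordinates $t$, let $s(x)\in\nu_x$ be the point on the plaque through $\lambda e_{v_0}b_{y_\tau}(t)$. By (\ref{Invariance}), $s$ is a well defined continuous section. Cover $X$ by $d+1$ open sets, the $i$-th being the disjoint union of the open stars, in the barycentric subdivision, of the barycentres of the $i$-simplices $S$. On the star of $\hat S$, use the chart $\phi_{\min S}\circ s$. Our composite is the map defined by this cocycle for $s^*\mathcal F$ and by the barycentric partition of unity. Finally, $s$ is linearly homotopic to the zero section within the domain of $\mathcal F$.
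\end{proof}

\subsection{Bounded cohomology}

Let $C^*_b$ denote bounded cochains. We need the following form of Gromov's mapping theorem (\cite{Gromov}; see \cite{Ivanov} and \cite{FM} for arbitrary spaces).

\begin{theorem}[Gromov]\label{Mapping}
A map of path connected spaces that is bijective on fundamental groups induces an isomorphism in bounded cohomology. In particular, the bounded cohomology of a simply connected space vanishes in positive degrees.
\end{theorem}

The same holds for Kan complexes, since a Kan complex is simplicially homotopy equivalent to the singular complex of its realisation.

\begin{corollary}\label{Simplicial}
Let $U_\bullet$ be a pointed simplicial space, with every $U_p$ path connected and $U_0$ simply connected. The total complex of $C_b^s(U_p)$ is acyclic in positive degrees.
\end{corollary}

\begin{proof}
Let $G_p=\pi_1(U_p)$. The singular simplices of $U_p$ with all their vertices at the base point form a Kan complex. It maps both to the singular complex of $U_p$ and to the nerve $NG_p$, naturally in $p$ and bijectively on $\pi_1$. So we may replace $C_b^s(U_p)$ by $C_b^s(NG_p)$.

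By the Eilenberg-Zilber-Cartier theorem (\cite{DP}), this double complex has the cohomology of its diagonal. That is the complex of bounded cochains on the simplicial set $p\mapsto G_p^{p+1}/G_p$. This set is the quotient of the contractible simplicial group $p\mapsto G_p^{p+1}$ by the subgroup $G_\bullet$. Hence it is a connected Kan complex with fundamental group $\pi_0(G_\bullet)$, which is trivial because $G_0$ is. Theorem \ref{Mapping} applies again.
\end{proof}

\subsection{Random changes of charts}

A \emph{test function} on $V$ is a function $\varphi(u)=\phi(u(x_1),\dots,u(x_m))$, with $\phi$ smooth. On any compact set, test functions are uniformly dense in the continuous functions. For a vector field $Y$ on $D_2$, put $Y\varphi(u)=\frac{\d}{\d t}|_{t=0}\,\varphi(u+tY\circ u)$.

Let $\mu$ be a measure with compact support in $V$. Suppose that, for all test functions,
$$\Bigl|\int Y\varphi\,\d\mu\Bigr|\leq C\sup_{\operatorname{supp}\mu}|\varphi|\ .$$
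Then there is a unique signed measure $Y\mu$ on $\operatorname{supp}\mu$ with $\int\varphi\,\d(Y\mu)=\int Y\varphi\,\d\mu$, and its total variation is at most $C$. We say that $\mu$ is \textbf{differentiable along} a set of fields if one constant $C$ serves for all of them.

Smoothing cochains by convolution is the classical method for Lie groups (\cite{HM}), and quasi-invariant measures on groups of finitely differentiable diffeomorphisms were found by Shavgulidze (\cite{Shavgulidze}). We need a measure carried by smooth maps. We build it with an iteration of Nash-Moser type (\cite{Moser}).

\begin{proposition}\label{Measure}
For every bounded set $\mathcal B\subset C^\infty(D_2,\RR^n)$ there is a probability measure with compact support in $V$, invariant under left composition with $K$, that is differentiable along $\mathcal B$.
\end{proposition}

\begin{proof}
Enlarge $\mathcal B$ so that it is stable under $K$. Invariance can then be obtained at the end, by averaging over $K$. Cutting off outside $D_{3/2}$, we may also assume that $\mathcal B$ is a bounded set of $2\pi$-periodic fields on $\RR^n$. Write $\|\cdot\|_k$ for the $C^k$ norm.

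Put $N_j=\exp((5/4)^j)$. Let $E_j$ be the space of $\RR^n$-valued trigonometric polynomials of degree at most $N_j$, and let $\Pi_j$ be a smooth Fourier cut-off with values in $E_j$. We have $\dim E_j\leq CN_j^n$, and the inequalities of Bernstein and Jackson read
$$\|A\|_k\leq C_kN_j^k\|A\|_0\quad(A\in E_j)\ ,\qquad\|Y-\Pi_jY\|_0\leq C_kN_j^{-k}\|Y\|_k\ .$$

Consider maps $u_j=\id+A_j$, $j\geq1$, with $A_j\in E_j$ and $\|A_j\|_0\leq\varepsilon N_j^{-1}$. The small number $\varepsilon$ only depends on $n$ and $\varepsilon_0$; in particular $\|DA_j\|_0\leq1/2$. Given $Y=Y_1\in\mathcal B$, define
$$Z_j=\Pi_jY_j\ ,\qquad Y_{j+1}=(Du_j)^{-1}(Y_j\circ u_j-Z_j)\ .$$
Notice that $Z_j$ only depends on $Y$ and $A_1,\dots,A_{j-1}$. Let $v_j=u_1\circ\dots\circ u_j$, and let $\partial_i$ be the derivative with respect to $A_i$ in the direction $Z_i$. The chain rule gives, by induction,
\begin{equation}\label{Carry}
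Y\circ v_j=\sum_{i\leq j}\partial_iv_j+Dv_j\cdot Y_{j+1}\ .
\end{equation}

We first bound high derivatives. Put $|Y|_{k,j}=\max_{i\leq k}N_j^{-i}\|Y\|_i$. Since $\|A_j\|_{i+1}\leq C_iN_j^i$, the chain rule yields
$$|Y_{j+1}|_{k,j}\leq C_k|Y_j|_{k,j}\leq C_k|Y_j|_{k,j-1}\ .$$
Hence, with constants that now depend on $\mathcal B$,
$$\|Y_j-Z_j\|_0\leq C_k^j\,(N_{j-1}/N_j)^k=C_k^jN_j^{-k/5}\ .$$
Let $\eta_j$ be the supremum of the left hand side over all $Y\in\mathcal B$ and all sequences $(A_i)$ as above. Then $\eta_j$ decays faster than any power of $N_j$. So there are integers $a_j\to\infty$, with $7\leq a_j\leq a_{j+1}\leq a_j+1$, and a constant $M$, such that
$$\eta_j\leq\tfrac14MN_j^{-3a_j}\ ,\qquad\|Y_1\|_0\leq MN_1^{-2a_1}\ .$$

From now on we require $\|A_j\|_0\leq r_j:=\varepsilon N_j^{-a_j}$. As $\|Z_j\|_1\leq CN_j\|Y_j\|_0$ and $\varepsilon$ is small,
$$\|Y_{j+1}\|_0\leq2\eta_j+2\|Z_j\circ u_j-Z_j\|_0\leq2\eta_j+\tfrac12N_j^{1-a_j}\|Y_j\|_0\ .$$
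Since $3a_j-1\geq\frac52(a_j+1)$, induction gives
\begin{equation}\label{Decay}
\|Y_j\|_0\leq MN_j^{-2a_j}\ .
\end{equation}

Each series $\sum_j\|A_j\|_k$ converges uniformly in the sequence $(A_j)$. From $\|Dv_j\|_{k-1}\leq(1+C_k\|A_j\|_k)\|Dv_{j-1}\|_{k-1}$ we see that all the derivatives of the $v_j$ stay bounded, and then $\|v_j-v_{j-1}\|_k\leq C_k\|A_j\|_k$. So $v_j$ converges in $C^\infty$, uniformly in $(A_j)$, to a map $u$. Since $\sum\|A_j\|_3\leq C\varepsilon$, we get $\|u-\id\|_2\leq C\varepsilon$, with $C$ independent of $\mathcal B$. Thus $u|_{D_1}$ ranges over a compact subset of $V$.

Now choose the $A_j$ independently, with densities $\rho_j$ proportional to $(r_j-\|A\|_0)_+$, and let $\mu$ be the law of $u|_{D_1}$. Its support is that compact set. The function $r_j-\|A\|_0$ is $1$-Lipschitz, and its mean on the ball of radius $r_j$ is $r_j/(\dim E_j+1)$. Therefore
$$\|\partial_Z\rho_j\|_{L^1}\leq(\dim E_j+1)\,\|Z\|_0/r_j\ .$$
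Insert (\ref{Carry}) in the expectation of $Y\varphi(v_j)$, and integrate the $i$-th term by parts in $A_i$. By (\ref{Decay}), the last term tends to zero as $j\to\infty$, and
$$\Bigl|\int Y\varphi\,\d\mu\Bigr|\leq C\Bigl(\sum_iN_i^{\,n-a_i}\Bigr)\sup_{\operatorname{supp}\mu}|\varphi|\ .$$
The series converges, and the bound does not depend on $Y\in\mathcal B$.
\end{proof}

\section{Main result: continuous simplices}

\begin{definition}
A singular cochain on $B\Gamma$ is \textbf{locally bounded} (respectively, \textbf{locally zero}) if every point of $BJ$ has a neighbourhood $O$ such that the cochain is bounded (respectively, zero) on the simplices of $\pi^{-1}O$. For cochains on $BJ$ we use the same terms, with the identity in place of $\pi$.
\end{definition}

In the compact-open topology, a neighbourhood of a constant simplex contains all the simplices that lie over some open set $O$ about its value. Hence \emph{continuous cochains are locally bounded}.

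\begin{lemma}\label{Subdivision}
The locally zero cochains, on $B\Gamma$ or on $BJ$, form an acyclic complex. Every class in $H^*(BJ)$ is represented by a continuous cocycle.
\end{lemma}

\begin{proof}
Let $\Sd$ be barycentric subdivision, and let $T$ be the usual homotopy with $\partial T+T\partial=1-\Sd$. If $w$ is locally zero, put
$$hw=\sum_{j\geq0}w\circ T\circ\Sd^j\ .$$
The sum is finite on each simplex, $hw$ is locally zero, and $\delta hw+h\delta w=w$. The condition that $\Sd^j\sigma$ be subordinate to an open cover is open in $\sigma$. So the sum is locally finite, and $hw$ is continuous if $w$ is.

By Lemma \ref{BJ}, $H^*(BJ)$ is the cohomology of the constant sheaf, and continuous Alexander-Spanier cochains are a fine resolution of that sheaf. Thus any class comes from a continuous function $a$ of the vertices of a simplex, with $\delta a$ locally zero. The cocycle $a-h\delta a$ is continuous and represents the class.
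\end{proof}

\begin{proposition}\label{LocBounded}
If $n\geq2$, the map $\pi$ identifies $H^*(BJ)$ with the cohomology of the locally bounded cochains on $B\Gamma$.
\end{proposition}

\begin{proof}
Consider the complex of presheaves on $BJ$ that assigns to $O$ the locally bounded cochains on $\pi^{-1}O$. The associated sheaves are fine, since a cochain can be multiplied by a continuous function of its first vertex. Their stalks are the direct limits of the complexes $C_b^*(\pi^{-1}O)$. By Lemma \ref{BJ} and Theorem \ref{Mapping}, these sheaves resolve the constant sheaf $\RR$.

Compatible cochains on the members of an open cover can be glued, by giving the value zero to the remaining simplices. As $BJ$ is paracompact, it follows (\cite{Bredon}, I.6.2) that the global sections are the locally bounded cochains modulo the locally zero ones. By Lemma \ref{Subdivision}, locally bounded cochains on $B\Gamma$ compute the cohomology of the constant sheaf on $BJ$.

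The same reasoning applies to locally bounded cochains on $BJ$, and to arbitrary cochains on $BJ$. The first of these complexes maps to the second by inclusion, and to the complex above by $\pi^*$. Both maps are morphisms of fine resolutions, and so they induce isomorphisms.
\end{proof}

In codimension one, Lemma \ref{Tube} only gives connectedness. That is enough if all the spaces $\Gamma_p$ are treated at once. The argument is valid for every $n$.

\begin{proposition}\label{Framed}
Let $\alpha\in H^d(B\Gamma)$, $d>0$, be represented by a continuous cocycle $c$. Then $\langle\alpha,X\rangle=0$ for every foliated cycle whose bundle $\nu$ is trivial.
\end{proposition}

\begin{proof}
The cohomology of $\|\Gamma_\bullet\|$ is that of the double complex $C^s(\Gamma_p)$. There, $\beta^*\alpha$ is represented by the cochains
$$c_p(\sigma)=c\bigl(\beta_{p*}(\Delta^p\times\sigma)\bigr)\ ,\qquad\sigma\colon\Delta^{d-p}\to\Gamma_p\ ,\quad0\leq p\leq d\ ,$$
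where $\times$ is the shuffle product. They are continuous for the jet topology.

Take as base point of $\Gamma_p$ the family of identity germs at $0$. By continuity at the corresponding constant simplices, there is a tube $O\subset J$ about the identity, over a ball centred at $0$, with the following property: each $c_p$ is bounded on the simplices of
$$\{\gamma\in\Gamma_p:\ \text{the jets of all the }\gamma_{ij}\text{ lie in }O\}\ .$$
For every $p\geq0$, let $U_p$ be the path component of the base point in this set. Then $U_\bullet$ is a pointed simplicial space, and $U_0$ is a ball. By Corollary \ref{Simplicial}, $\beta^*\alpha$ vanishes on $\|U_\bullet\|$.

By Lemma \ref{Tube}, $U_d$ contains the inverse image of a tube about the base point. Apply Lemma \ref{Small} with $u_v=\id$ and with the frames given by a global section of $P$. As the mesh tends to zero, the $y_\tau$ tend uniformly to $(\id,\dots,\id)$. So the maps $\gamma_{y_\tau}$ eventually take values in $U_d$, and the classifying map of $X$ factors, up to homotopy, through $\|U_\bullet\|$.
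\end{proof}

\begin{theorem}\label{MainOne}
Let $n\geq1$. A class in $H^*(B\Gamma)$ is represented by a continuous cocycle if and only if it is a polynomial in the Pontryagin classes of the normal bundle.

If $n\geq2$, the graded vector space $H^*_c(B\Gamma\to BJ)$ contains $\RR[p_1,\dots,p_{[n/2]}]$ as a direct summand.
\end{theorem}

\begin{proof}
Pontryagin polynomials come from $BJ$, so they have continuous representatives by Lemma \ref{Subdivision}.

Let $n\geq2$. As continuous cochains are locally bounded, Proposition \ref{LocBounded} factors the natural map as
$$H^*_c(B\Gamma\to BJ)\longrightarrow H^*(BJ)\xrightarrow{\ \pi^*\ }H^*(B\Gamma)\ .$$
The first arrow is onto, again by Lemma \ref{Subdivision}. Both assertions follow.

If $n=1$, every foliated cycle has a double cover on which $\nu$ is trivial. By Proposition \ref{Framed}, continuous classes of positive degree vanish on all foliated cycles, and hence they are zero.
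\end{proof}

\begin{corollary}
The conjecture of Bott and Haefliger fails in every codimension. Namely, the Godbillon-Vey class has no continuous representative for any $n\geq1$, and the two sides of (\ref{Conj}) are not isomorphic as vector spaces for any $n\geq2$.
\end{corollary}

\begin{proof}
The Godbillon-Vey class is a non-zero element of the image of $\chi$ (\cite{BH}). Its degree $2n+1$ is odd, so it is not a Pontryagin polynomial. For the second assertion, $H^*(\a_n,O_n)$ has finite dimension (\cite{GF}, \cite{BH}), whereas $\RR[p_1]$ does not.
\end{proof}

\section{Main result: smooth simplices}

A function on $BJ$ is \emph{smooth} if, locally, it is a smooth function of finitely many of the $t_i$ and of finitely many coordinates of the jets $\gamma_{ij}$. A map into $BJ$ is smooth if it is continuous and pulls smooth functions back to smooth functions. A simplex $\sigma$ of $B\Gamma$ is smooth if $\pi\circ\sigma$ is. A family $\{\sigma_s\}_{s\in\RR}$ of simplices of $B\Gamma$ is smooth if the map $(s,t)\mapsto\pi\sigma_s(t)$ is.

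\begin{definition}
A cochain $c$ on the smooth simplices of $B\Gamma$ is \textbf{$C^k$-regular}, for $0\leq k\leq\infty$, if $s\mapsto c(\sigma_s)$ is of class $C^k$ for every smooth family. Such a cocycle \emph{represents} $\alpha\in H^*(B\Gamma)$ if both take the same values on smooth cycles.
\end{definition}

For $k=\infty$, this is the counterpart of the regularity condition of \cite{NS}. For $k=0$, it holds whenever $c$ is continuous for the $C^r$ convergence of simplices, for some $r\leq\infty$. We only use regularity through the following notion.

\begin{definition}
A \textbf{local formula} for $\alpha\in H^d(B\Gamma)$ is a continuous function $f\colon V^{d+1}\to\RR$ such that $f(gy)=f(y)$ in the situation of (\ref{Invariance}), and such that
\begin{equation}\label{Formula}
\langle\alpha,X\rangle=\sum_\tau\pm f(y_\tau)
\end{equation}
in the situation of Lemma \ref{Small}. The sign compares the order of $\tau$ with the orientation of $X$.
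\end{definition}

\begin{lemma}\label{RegularLocal}
A class represented by a $C^0$-regular cocycle $c$ has a local formula.
\end{lemma}

\begin{proof}
Put $\sigma_y(t)=\beta_d(t,\gamma_y(t))$. The chain $\Sd\,\sigma_y$ is smooth, and we set $f(y)=c(\Sd\,\sigma_y)$. Invariance follows from (\ref{Invariance}), and (\ref{Formula}) from Lemma \ref{Small}. A smooth curve in $V^{d+1}$ gives smooth families of simplices, so $f$ is continuous along smooth curves. On an open set of a Fr\'echet space this implies continuity (\cite{KM}, Thm. 4.11).
\end{proof}

Let $f$ be a local formula for a class $\alpha$ of degree $d>0$. Averaging (\ref{Formula}) over all the orders of the vertices, we see that the skew-symmetrisation of $f$ is also a local formula. So we assume that $f$ is alternating. For signed measures with compact support in $V$, put
$$F(\mu_0,\dots,\mu_d)=\int f\ \d\mu_0\cdots\d\mu_d\ .$$

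Given a $K$-invariant probability measure $\mu$ with compact support in $V$, define
$$\omega_\mu(Y_1,\dots,Y_d):=d!\ F(\mu,Y_1\mu,\dots,Y_d\mu)$$
on the vector space of those fields $Y$ for which $Y\mu$ exists. This form is alternating and $K$-invariant. It vanishes when an argument lies in the Lie algebra of $K$, since then $Y\mu=0$. In other words, it is $K$-basic.

\begin{lemma}\label{Integral}
Let $X$ be a foliated cycle, and fix a Riemannian metric on $P$. If $\mu$ is differentiable along $\{\theta^\lambda(w):|w|\leq1\}$, then $\omega_\mu(\theta^\lambda)$ is a continuous $d$-form on $X$, and
$$\langle\alpha,X\rangle=\int_X\omega_\mu(\theta^\lambda)\ .$$
\end{lemma}

\begin{proof}
Consider sequences of measures that have bounded total variation, are supported in one compact set, and converge on test functions. By the Stone-Weierstrass theorem, $F$ is jointly continuous along such sequences. This gives the continuity of the form.

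Use the edgewise subdivisions of a fixed smooth triangulation. They have mesh $O(h)$ and $O(h^{-d})$ simplices, with $h\to0$. Choose the $u_v$ in Lemma \ref{Small} independently, with law $\mu$, and take the expectation of (\ref{Formula}). Writing $g_i=g_\lambda(e_{v_0},e_{v_i})$, the simplex $\tau$ contributes, up to its sign,
$$F_\tau=F(\mu,g_1\mu,\dots,g_d\mu)=F(\mu,\ g_1\mu-\mu,\ \dots,\ g_d\mu-\mu)\ .$$
The second equality holds because $F$ is alternating. By $K$-invariance, $F_\tau$ does not depend on the frames, so we may take them from a local section $e$ of $P$.

It is enough to prove that $F_\tau=\int_\tau\omega_\mu(\theta^\lambda)+o(h^d)$, uniformly in $\tau$. By compactness, we only have to consider sequences of simplices for which, in some chart, $v_0\to x$ and $h^{-1}(v_i-v_0)\to w_i$.

Let $e(t)$ be the lift by $e$ of the segment from $v_0$ to $v_i$, and put $G_t=g_\lambda(e(0),e(t))$. The cocycle relation gives $\dot G_t=DG_t\cdot\xi_t$, where $\xi_t=\theta^\lambda(\dot e(t))$. Hence, for every test function,
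$$\int\varphi\ \d(g_i\mu-\mu)=\int_0^1\!\!\int\xi_t(\varphi\circ G_t)\ \d\mu\ \d t\ .$$
It follows that the measures $h^{-1}(g_i\mu-\mu)$ have bounded total variation, and that they converge on test functions to $\theta^\lambda(e_*w_i)\mu$. Their supports lie in one compact subset of $V$. Therefore
$$h^{-d}F_\tau\longrightarrow\frac1{d!}\,\omega_\mu(\theta^\lambda)_x(w_1,\dots,w_d)\ ,$$
and this is also the limit of $h^{-d}\int_\tau\omega_\mu(\theta^\lambda)$.
\end{proof}

The form $\omega_\mu$ depends on the cycle, through $\mu$, and it need not have finite order. Homotheties remove both defects.

\begin{proposition}\label{Homogeneity}
Every class that has a local formula lies in the image of $\chi$.
\end{proposition}

\begin{proof}
The case $d=0$ is trivial, so let $d>0$. Give weight $m$ to the homogeneous polynomial vector fields of degree $m+1$. Let $\mathcal W$ be the space of $K$-basic $d$-cochains of $\a_n$ of total weight zero. All weights are at least $-1$, so these cochains only involve fields of weight less than $d$. Thus $\mathcal W$ has finite dimension. To each foliated cycle we attach the set
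$$\mathcal W_X=\Bigl\{\omega\in\mathcal W:\ \int_X\omega(\theta)=\langle\alpha,X\rangle\Bigr\}\ ,$$
which is either empty or an affine subspace.

We claim that any finite number of these sets have a common point. On each of the cycles involved, Taylor's formula gives
$$\theta^\lambda=\sum_{m=-1}^{d-1}\lambda^m\theta_m+\lambda^d\zeta_\lambda\ .$$
Here $\theta_m$ takes values in the fields of weight $m$, and the fields $\zeta_\lambda(w)$, for $|w|\leq1$ and $\lambda$ small, form a bounded subset of $C^\infty(D_2,\RR^n)$. By Proposition \ref{Measure}, there is one measure $\mu$ that is differentiable along these bounded sets and along a basis of the polynomial fields of weight less than $d$. Lemma \ref{Integral} then applies, with this same $\mu$, to each of the cycles and to every small $\lambda$.

Restrict $\omega_\mu$ to the polynomial fields of weight less than $d$, and let $\omega_m$ be its component of total weight $m$, which is still $K$-basic. In the expansion of $\omega_\mu(\theta^\lambda)$, a term that contains $\zeta_\lambda$ is $O(\lambda^{d-(d-1)})$. Hence
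$$\langle\alpha,X\rangle=\sum_{m=-d}^{0}\lambda^m\int_X\omega_m(\theta)+O(\lambda)\ .$$
The left hand side does not depend on $\lambda$. So the terms with $m<0$ vanish, and $\omega_0\in\mathcal W_X$. This proves the claim.

A finite intersection of least dimension is contained in every $\mathcal W_X$. Let $\omega$ be one of its points. By (\ref{Chi}), it only remains to check that $\d\omega=0$.

Given polynomial fields $Y_0,\dots,Y_d$, foliate a neighbourhood of the origin in $\RR^{d+1}\times\RR^n$ by the fibres of $(s,v)\mapsto v+\sum s_iY_i(v)$. In the constant frame, $\theta(\partial/\partial s_i)=Y_i$ at $s=0$. Each small sphere about $s=0$ is a foliated cycle that bounds, so the integral of $\omega(\theta)$ over it is zero. By Stokes' theorem, $\d(\omega(\theta))$ vanishes at $s=0$. That is, $\d\omega(Y_0,\dots,Y_d)=0$.
\end{proof}

What is left is a problem of invariant theory, which was solved by Gelfand and Fuks (\cite{GF}, \cite{BH}): $H^*(\a_n,O_n)$ is the cohomology of
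$$WO_n=\Lambda(h_i:\ i\text{ odd},\ i\leq n)\otimes\RR[c_1,\dots,c_n]/(\deg>2n)\ ,$$
where $\deg c_i=2i$ and $\d h_i=c_i$. Under this identification, $\chi$ is given by the Chern-Weil construction of \cite{Bott72}.

\begin{theorem}\label{MainTwo}
Let $n\geq1$ and $0\leq k\leq\infty$. A class in $H^*(B\Gamma)$ is represented by a $C^k$-regular cocycle if and only if it lies in the image of $\chi\colon H^*(\a_n,O_n)\to H^*(B\Gamma)$.
\end{theorem}

\begin{proof}
Necessity follows from Lemma \ref{RegularLocal} and Proposition \ref{Homogeneity}.

For the converse, we carry out the construction of \cite{Bott72} on $BJ$. This space is Lindel\"of and has smooth bump functions. So it has a locally finite smooth partition of unity $\{\psi_i\}$ subordinate to the sets $\{t_i>0\}$. The first derivatives of the $\gamma_{ij}$ define a vector bundle that is trivialised over these sets. Glue the trivial connections and the standard metrics by means of the $\psi_i$. We get a connection $\nabla$ and a metric, and the mean of $\nabla$ and its adjoint is a metric connection $\nabla'$.

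The Chern forms $c_i(\nabla)$ and the transgressions $h_i(\nabla,\nabla')$ are, locally, finite sums of products of smooth functions and their differentials. On a smooth simplex of $B\Gamma$, the curvature of $\nabla$ lies in the ideal generated by the differentials of the $n$ transverse coordinates. So these forms define a morphism from $WO_n$ to the de Rham complex of the simplex. Integrating the image of a cocycle of $WO_n$, we obtain a $C^\infty$-regular cocycle that represents its class under $\chi$.
\end{proof}

\section{Appendix: Continuous forms on the nerve}

Each $\Gamma_p$ is a non-Hausdorff manifold, \'etale over $\RR^n$. A cocycle of total degree $d$ in the double complex $\Omega^s(\Gamma_p)$ defines a class $\alpha\in H^d(B\Gamma)$ (\cite{BSS}). On a foliated manifold, $\alpha$ is represented by the \v{C}ech-de Rham cocycle obtained by substituting the transition functions.

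Haefliger's theorem (\cite{Haefliger76}) implies that $\alpha$ lies in the image of $\chi$ when the coefficients of the forms are smooth functions on $J_p$; in particular, they must locally have finite order. Neither smoothness nor finite order is needed.

\begin{theorem}
Let $\omega_p\in\Omega^{d-p}(\Gamma_p)$, $0\leq p\leq d$, be the components of a cocycle. If their coefficients, in the coordinates of $\RR^n$, are continuous for the jet topology, then the class $\alpha$ of this cocycle lies in the image of $\chi$.
\end{theorem}

\begin{proof}
We use the submersions $\phi_v$ and the section $s$ from the proof of Lemma \ref{Small}. The cycle $s(X)$ is piecewise smooth, and $s(\tau)$ lies in the domain of $\phi_v$ for every vertex $v$ of $\tau$. So the \v{C}ech-de Rham cocycle can be evaluated on it by the Alexander-Whitney formula. This gives (\ref{Formula}), with
$$f(y)=\sum_{p=0}^d\pm\int_{[p,\dots,d]}(\gamma_y^{\,p})^*\omega_p\ .$$
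Here $[p,\dots,d]$ is a face of $\Delta^d$, the map $\gamma_y^{\,p}\colon\Delta^d\to\Gamma_p$ retains the entries of $\gamma_y$ with $i,j\leq p$, and the signs only depend on $p$ and $d$.

The function $f$ is invariant by (\ref{Invariance}). It is continuous, because the jet of $\gamma_y(t)$ and the $t$-derivatives of $y_0^{-1}b_y(t)$ are continuous in $(t,y)$. Hence $f$ is a local formula, and Proposition \ref{Homogeneity} applies.
\end{proof}

\end{document}
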